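\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\ucr}{cr}
\def\tree{{\mathcal T}}

\title{On the layout area of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leiserson and Valiant proved that every planar graph with $n$ vertices and
maximum degree $4$ can be laid out in a grid of area $O(n\log^2 n)$. Leighton
found planar graphs that need area $\Omega(n\log n)$. These bounds date from the
early 1980s. In this paper we prove that area $O(n\log n\log\log n)$ always
suffices. Thus the worst case is $n(\log n)^{1+o(1)}$, and Leighton's examples
are extremal up to a factor of $\log\log n$, which we do not remove. We also
deduce that the crossing number of a graph, planar or not, determines its layout
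area up to a factor of $O(\log n\log\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{layout} of a graph $G$ places its vertices at distinct points of a
rectangular grid, and draws its edges as pairwise edge-disjoint paths in the
grid. No path may run through a vertex, and two paths with a common interior
point must cross there. The \emph{layout area} $\area(G)$ is the least number of
points in a grid that contains a layout of $G$. Throughout, graphs are simple and
have maximum degree at most $4$.

\subsection{The layout area of planar graphs}

Layouts go back to Thompson's model of an integrated circuit~\cite{thompson}.
Leiserson~\cite{leiserson} and Valiant~\cite{valiant} independently showed that
planar graphs with $n$ vertices have layout area $O(n\log^2n)$. They split the
graph recursively with the planar separator theorem, and restore each deleted
edge using a few new rows and columns. Each of the $O(\log n)$ levels of the
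recursion adds $O(\sqrt n)$ to the side of the grid.

Leighton~\cite{leighton} proved that the \emph{tree of meshes}, which is planar,
needs area $\Omega(n\log n)$. He also constructed nonplanar graphs with separators
of size $O(\sqrt n)$ that need area $\Omega(n\log^2n)$. So the upper bound cannot
be improved by using only the existence of such separators. The problem of closing
the gap for planar graphs has been open since then
(see~\cite{bhattleighton,leightonbook}). To our knowledge, neither bound has been
improved.

\subsection{Crossing numbers and the embedding method}

Each vertex and each crossing of a layout occupies a grid point, and so
$\area(G)\ge n+\ucr(G)$, where $\ucr(G)$ is the crossing number of $G$. In the
other direction, the known bound is
$\area(G)=O((n+\ucr(G))\log^2n)$~\cite{bhattleighton,leightonbook}.

Balogh, Lea\~nos and Salazar~\cite{bls} use
the embedding method, a technique that originates with
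Leighton~\cite{leightonbook}. They turn the crossings of an optimal drawing into
vertices. In the resulting plane graph they find many edges that have cheap,
pairwise disjoint detours. They delete these edges, draw what is left, and then
restore each edge along its detour.

We also delete and restore edges, but pay in area instead of crossings. Their detours are short
paths through vertices of small degree. Ours run through an auxiliary square mesh,
with bounded congestion. We do not use their lemmas, and most of our work goes into
finding the meshes and keeping their total size linear.

\subsection{The main result}

\begin{theorem}\label{thm:planar}
There is a constant $C$ such that every planar graph $G$ with $n\ge4$ vertices and
maximum degree at most $4$ satisfies
\[
\area(G)\le C\,n\log n\log\log n.
\]
\end{theorem}

Together with Leighton's lower bound, this determines the exponent of the
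logarithm. It falls short of the exact order of growth by the factor $\log\log n$.
The same improvement holds for nonplanar graphs.

\begin{theorem}\label{thm:general}
There is a constant $C$ such that every graph $G$ with $n\ge4$ vertices and maximum
degree at most $4$ satisfies
\[
n+\ucr(G)\le\area(G)\le C\,(n+\ucr(G))\log n\log\log n.
\]
\end{theorem}

Wood and Telle~\cite{woodtelle} proved that graphs of bounded degree with a fixed
excluded minor have crossing number $O(n)$. Hence we obtain the following.

\begin{corollary}
For each fixed graph $F$, the $F$-minor-free graphs with $n$ vertices and maximum
degree at most $4$ have layout area $O(n\log n\log\log n)$.
\end{corollary}

Here is an outline of the proof of Theorem~\ref{thm:planar}. We split $G$
recursively into clusters. At each stage, the edges between clusters are routed
through meshes, with each cluster attached to one cell of a mesh. We arrange that,
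if the meshes have sides $S_1,S_2,\ldots$, then $\sum S_i^2=O(n)$. This sum runs
over all levels of the recursion together, whereas separators give only $O(n)$ for
each level.

It remains to lay out a mesh whose cells carry clusters of very different sizes.
We do this by repeated quartering. If the four quarters need the same area, then
their wires line up and joining them is essentially free. In general the cost is
proportional to the imbalance between the quarters, and a concavity argument bounds
the sum of the squared imbalances.

Several of the tools are classical. Disc packings were used to find separators by
Miller, Teng, Thurston and Vavasis~\cite{mttv}. Our cells come from a
Calder\'on--Zygmund and Whitney type decomposition~\cite{stein}. The concavity
argument is a simple case of the Bellman function technique~\cite{nazarovtreil}.
Routing a graph through a tree of meshes is an idea of Bhatt and
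Leighton~\cite{bhattleighton}.

Section~\ref{sec:discs} contains two lemmas on disc packings, which we use in
Section~\ref{sec:meshes} to find the meshes. In Section~\ref{sec:emb} we develop
the embedding method for layouts, and in Section~\ref{sec:demands} we apply it to
our decomposition. Theorems~\ref{thm:planar} and~\ref{thm:general} are proved in
Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} has some closing remarks.

\section{Two lemmas on disc packings}\label{sec:discs}

Until Section~\ref{sec:proofs}, $G$ is a fixed planar graph with $n\ge4$ vertices.
The constants hidden in $O(\cdot)$ are absolute, and $\log$ is to base $2$.

By Koebe's theorem~\cite{koebe}, there are discs with disjoint interiors, one for
each vertex, such that the discs of adjacent vertices touch. We identify each
vertex $v$ with the centre of its disc, and let $r(v)$ be the radius. Edges are
drawn as segments, so $uv$ has length $r(u)+r(v)$ and lies in the union of two
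discs. For $U\subseteq V(G)$ we let $r(U):=\sum_{v\in U}r(v)$.

Squares are closed and axis-parallel. The square $tQ$ has the same centre as $Q$
and $t$ times its side.

\begin{lemma}\label{lem:packing}
Let $Q$ be a square of side $\rho$.
\begin{enumerate}
\item If $Q$ contains at least two vertices, then $r(U)=O(\rho\sqrt{|U|})$ for
every set $U$ of vertices in $Q$.
\item Only $O(1)$ edges of length at least $\rho/100$ meet $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), each vertex in $Q$ has radius at most $2\rho$, so its disc lies in $5Q$.
Hence $\sum_{v\in U}\pi r(v)^2\le25\rho^2$, and the Cauchy--Schwarz inequality
applies.

In (2), each such edge has an end whose disc has radius at least $\rho/400$ and
meets $2Q$. This disc contains a disc of radius $\rho/400$ lying in $3Q$. So there
are $O(1)$ such ends, and each has degree at most $4$.
\end{proof}

\begin{lemma}\label{lem:cheap}
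Let $Q$ be a square of side $\rho$, and let $U\subseteq V(G)$. Then there is a
$t\in[1,1.1]$ such that the number of edges of $G[U]$ that meet the boundary of
$tQ$ is
\[
O\bigl(1+r(U\cap(1.2Q\setminus0.9Q))/\rho\bigr).
\]
\end{lemma}

\begin{proof}
Choose $t$ uniformly at random. By Lemma~\ref{lem:packing}, only $O(1)$ edges of
length at least $0.011\rho$ meet $1.1Q$. A shorter edge $uv$ can meet the boundary
of $tQ$ only if $u,v\in1.2Q\setminus0.9Q$, and it does so with probability at most
$20(r(u)+r(v))/\rho$. Now take expectations.
\end{proof}

We write $Q^+$ for such a square $tQ$, and say that it is \emph{chosen for} $U$.

\section{Meshes in planar graphs}\label{sec:meshes}

We construct a rooted tree $\tree$ with four kinds of nodes. \emph{Clusters},
\emph{chains} and \emph{parts} are nonempty sets of vertices, and are called
\emph{set nodes}. The remaining nodes are squares. The root is the cluster $V(G)$,
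and a cluster with one vertex has no children. Two nodes may be equal as sets, but
we still regard them as distinct.

\subsection{From a cluster to its parts}

Let $T$ be a cluster with $|T|\ge2$. Let $B$ be a smallest square that contains
more than half of the vertices of $T$, and let $b>0$ be its side. For $j\ge0$, let
$B_j:=(2^jB)^+$, chosen for $T$.

Cut $B_0$ into four equal squares $Q_1,\ldots,Q_4$, and choose each $Q_i^+$ for
$T$. Assign each vertex of $T\cap B_0$ to the first $Q_i^+$ that contains it. The
nonempty classes are the \emph{inner parts} of $T$, and their \emph{home} is $B_0$.
For $j\ge1$, let $R_j:=T\cap(B_j\setminus B_{j-1})$. The nonempty sets $R_j$ are
the \emph{outer parts} of $T$, and the home of $R_j$ is $B_j$.

Each $Q_i^+$ has side less than $b$, so each inner part has at most $|T|/2$
vertices. The outer parts have fewer than $|T|/2$ vertices in total. Every home
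contains $B$, and so contains at least two vertices.

A \emph{chain} is a union of consecutive outer parts. The children of $T$ are its
inner parts and, if it has outer parts, the chain formed by all of them. In a chain
$X$, choose a \emph{median} part, so that the parts before it have at most $|X|/2$
vertices in total, and so do the parts after it. The children of $X$ are the median
and the (at most two) chains formed by the parts before and after it.

If $Y$ is a chain, or a cluster with at least two vertices, let $k(Y)$ be the number
of edges of $G[Y]$ whose ends lie in different children of $Y$. For a part $R$, let
$\sigma(R)$ be $r(R)$ divided by the side of its home. We put $\sigma(R_j):=0$ if
$R_j$ is empty. Finally, let $\tau(T):=r(T)/\rho(T)$, where $\rho(T)$ is the side of
a smallest square containing $T$.

\begin{lemma}\label{lem:parts}
There is an absolute constant $C_0$ such that the following hold.
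\begin{enumerate}
\item $\tau(T)^2\le C_0\sum_R\sigma(R)^2$, where $R$ ranges over the parts of $T$.
\item Let $X$ be $T$ or one of its chains in $\tree$. Then the sum of $(k(Y)+1)^2$,
over $X$ and the chains of $T$ below $X$, is $O\bigl(\sum_R(1+\sigma(R)^2)\bigr)$,
where $R$ ranges over the parts of $T$ contained in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $b\le\rho(T)$. If $j\ge2$ and $R_j\ne\emptyset$, then $T$ has a vertex in
$B$ and a vertex outside $2^{j-1}B$, so $2^jb\le8\rho(T)$. The sides of the $B_j$
grow geometrically. Hence the squared sides of the homes of the parts add up to
$O(\rho(T)^2)$, and (1) follows from the Cauchy--Schwarz inequality.

An edge counted by $k(T)$ meets the boundary of $B_0$ or of some $Q_i^+$. The
squares $1.2B$ and $1.2Q_i$ lie in $B_1$. By Lemma~\ref{lem:cheap}, $k(T)$ is
therefore $O(1+\sum\sigma(R))$, where the sum is over the inner parts and $R_1$.

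For $j\ge1$, Lemma~\ref{lem:cheap} shows that the boundary of $B_j$ meets
$O(1+\sigma(R_j)+\sigma(R_{j+1}))$ edges of $G[T]$. Let $Y$ be a chain with median
$R_j$. An edge counted by $k(Y)$ meets the boundary of $B_{j-1}$ or of $B_j$. We
need the first boundary only if $Y$ has a part before $R_j$, and then
$R_{j-1}\subseteq Y$. Similarly, we need the second only if $Y$ has a part after
$R_j$, and then $R_{j+1}\subseteq Y$. Thus $k(Y)=O(1+\sum\sigma(R))$, where the sum
is over those of $R_{j-1},R_j,R_{j+1}$ that lie in $Y$. Each outer part is the
median of exactly one chain, so (2) follows.
\end{proof}

\subsection{From a part to smaller clusters}

Fix $\lambda:=256C_0+100$. Let $R$ be a part, and let $S=S(R)$ be the least power of
$2$ with $S\ge\lambda(1+\sigma(R))$. While we deal with $R$, we rescale the plane so
that its home is $[0,S]^2$. Then $r(R)=\sigma(R)S\le S^2/\lambda$.

A point $x$ of the home is \emph{good} if every square $Q$ with centre $x$ and side
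$h\ge1$ satisfies
\[
r(R\cap Q)\le h^2\qquad\text{and}\qquad|R\cap Q|\le\lambda|R|h/S.
\]
Disjoint squares that violate the first inequality have total area at most
$S^2/\lambda$. Disjoint squares that violate the second have total side at most
$S/\lambda$, and so total area at most $S^2/\lambda^2$. By the Vitali covering
lemma, the points that are not good lie in a set of area at most $50S^2/\lambda$. In
particular, good points exist.

The only child of $R$ in $\tree$ is its home. Starting there, we cut a square $Q$
into four equal children whenever its side is greater than $1$ and $3Q$ contains a
good point. The squares that are not cut are the \emph{cells}, and the whole
subdivision is the \emph{mesh} of $R$. Two cells \emph{touch} if they intersect.

\begin{lemma}\label{lem:cells}
The following hold, where $Q$ is any cell and $\ell$ is its side.
\begin{enumerate}
\item The cells of side greater than $1$ have total area at most $50S^2/\lambda$.
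\item $r(R\cap2Q)\le100\ell^2$ and $|R\cap2Q|\le10\lambda|R|\ell/S$.
\item Every cell that touches $Q$ has side at least $\ell/2$, and every cell that
meets $1.2Q$ touches $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cell of side greater than $1$ contains no good point, which gives (1). The home
is cut, so $Q$ has a parent square $P$, and $3P$ contains a good point $x$. The
square with centre $x$ and side $10\ell$ contains $2Q$, which gives (2).

Suppose that a cell of side at most $\ell/4$ touches $Q$, and let $P'$ be its
parent. Then $3P'\subseteq3Q$, so $3Q$ contains a good point, and $Q$ would have
been cut. This proves the first statement in (3). It follows that the cells touching
$Q$ cover $2Q\cap[0,S]^2$, which gives the second.
\end{proof}

Order the cells arbitrarily, and choose $Q^+$ for $R$ for each cell $Q$. Assign each
vertex $v\in R$ to the first cell $Q$ with $v\in Q^+$, and call this cell $Q(v)$. If
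the set of vertices assigned to $Q$ is nonempty, it is a new cluster, and is the
only child of $Q$. Each new cluster has at most $|R|\le|T|/2$ vertices, so the
construction of $\tree$ terminates.

We now find detours for the edges between these clusters. Given an integer $c$, mark
$c$ \emph{slots} in the interior of each unit segment of the integer grid. A
\emph{route} for an edge $uv$ is a sequence of cells from $Q(u)$ to $Q(v)$, together
with a slot on the common boundary of each two consecutive cells.

\begin{lemma}\label{lem:routes}
There is an absolute constant $c\ge1$ such that the edges of $G[R]$ with ends in
different clusters of the mesh can be given routes, with no slot used twice.
\end{lemma}

\begin{proof}
For such an edge $uv$, take the curve that goes straight from the centre of $Q(u)$
to $u$, then to $v$, and then to the centre of $Q(v)$. We claim that a cell $Q$ of
side $\ell$ meets $O(\ell)$ of these curves.

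Measure the distance between cells in the graph of touching cells. By
Lemma~\ref{lem:cells}(3), there are $O(1)$ cells within distance $4$ of $Q$, and
their sides are between $\ell/16$ and $16\ell$. The first and last segments of the
curve lie in $Q(u)^+$ and $Q(v)^+$, respectively. So if the curve meets $Q$, then
the edge $uv$ meets a cell $Q_1$ within distance $2$ of $Q$.

By Lemma~\ref{lem:packing}, only $O(1)$ such edges are at least $1/100$ as long as
the side of $Q_1$. If $uv$ is shorter, then $u,v\in1.2Q_1$, and so $Q(u)$ and $Q(v)$
are within distance $4$ of $Q$. Let $Q_2$ be the earlier of these two cells. Then
$uv$ meets the boundary of $Q_2^+$. By Lemmas~\ref{lem:cheap}
and~\ref{lem:cells}(2), this boundary meets $O(\ell)$ edges of $G[R]$. The claim
follows.

Perturb the curves slightly so that they avoid the integer points and cross grid
lines transversally. Each curve has three segments, so it crosses the boundary of a
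cell at most six times. Two cells that share a segment share a whole side of the
smaller one. If $c$ is large enough, that side has a separate slot for each passage
across it.
\end{proof}

\subsection{The size of the decomposition}

The next lemma is where planarity gives more than separators do.

\begin{lemma}\label{lem:workhorse}
The tree $\tree$ has height $O(\log n)$. Moreover, every set node $X$ satisfies
\[
\sum_R S(R)^2+\sum_Y(k(Y)+1)^2=O(|X|).
\]
Here $R$ ranges over the parts in the subtree rooted at $X$, and $Y$ over the chains
and the clusters with at least two vertices in this subtree.
\end{lemma}

\begin{proof}
Let $R$ be a part of a cluster $T$, and let $U$ be a cluster in the mesh of $R$.
There are at most $\log(|T|/|R|)$ chains between $T$ and $R$. If the cell of $U$ has
side $2^{-d}S$, then Lemma~\ref{lem:cells}(2) gives $d\le\log(|R|/|U|)+O(1)$. Since
$|U|\le|T|/2$, the path from $T$ to $U$ has length $O(\log(|T|/|U|))$, and these
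bounds telescope. A path may also end at a cell with no cluster. This adds only
$O(\log n)$, since $S=O(\sqrt n)$ by Lemma~\ref{lem:packing}(1). The bound on the
height follows.

Now let $R$ be a part whose mesh has $q$ clusters, so that $q\le S^2$. We estimate
$r(R)=\sigma(R)S$. The clusters with one vertex contribute $O(S\sqrt q)$, by
Lemma~\ref{lem:packing}(1). The clusters in cells of side $1$ contribute at most
$100q\le100S\sqrt q$. Any other cluster $U$, in a cell of side $\ell$, has
$r(U)\le1.1\,\ell\,\tau(U)$. By Lemma~\ref{lem:cells}(1) and the Cauchy--Schwarz
inequality, these other clusters contribute at most
$8S\bigl(\sum\tau(U)^2/\lambda\bigr)^{1/2}$. Therefore
\[
\sigma(R)^2\le O(q)+\frac{128}{\lambda}\sum_U\tau(U)^2
\le O(q)+\frac12\sum_U\ \sum_{R'\text{ part of }U}\sigma(R')^2,
\]
where $U$ ranges over the clusters of the mesh with at least two vertices. The
second inequality uses Lemma~\ref{lem:parts}(1) and the choice of $\lambda$.

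Add these inequalities over all the parts in the subtree rooted at $X$, and let $M$
be the sum of the left-hand sides. The subtree has at most $2|X|$ clusters, since
each cluster with more than one vertex splits into at least two. Hence
$M\le O(|X|)+M/2$, and so $M=O(|X|)$. There are no more parts than clusters in the
subtree, and $S(R)\le2\lambda(1+\sigma(R))$. The lemma now follows from
Lemma~\ref{lem:parts}(2).
\end{proof}

\section{The embedding method: adding edges with few rows and columns}\label{sec:emb}

It is convenient to relax the notion of a layout. In a \emph{wiring}, vertices are
again distinct grid points, and edges are paths (\emph{wires}) that run through no
vertex. However, each grid edge may be used by up to four wires, and wires may meet
in any way. If concatenating wires produces a walk, we shorten it to a path.

A wire may also have a \emph{loose end}, which leaves the grid at one end of a row
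or column. Such a position is a \emph{pin}, and each pin is used at most once. On a
side with $p\ge x$ points, the $x$ \emph{evenly spaced} pins are those in positions
$\lceil ip/x\rceil$, for $i=1,\ldots,x$. For real $W$ and $H$, a graph \emph{fits
in} $W\times H$ if it has a wiring with at most $W$ columns and at most $H$ rows.

The first lemma is the insertion technique of~\cite{leiserson,valiant}.

\begin{lemma}\label{lem:insert}
Consider a wiring with no loose ends, at most $p-4k$ columns, and at most $q-4k$
rows. Suppose that $k$ new wires are required, and that each of their ends is
prescribed to be a vertex or a pin of the grid with $p$ columns and $q$ rows.
Suppose also that no pin is prescribed twice, and that all degrees remain at most
$4$. Then the enlarged graph has a wiring in this grid.
\end{lemma}

\begin{proof}
Consider an end prescribed to be a vertex $v$. One of the four directions at $v$ is
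unused. Insert a new row or column next to $v$ on that side, stretching the wires
that cross it. Run a lead from $v$ to the new line, and then along this line to the
boundary. After doing this for every such end, pad the grid to $p-2k$ columns and
$q-2k$ rows, extending the leads.

Now add a margin of $k$ lines on each side. Give the $i$th new wire the $i$th line of
each margin. These four lines form a connected set. Extend the leads of this wire
straight out to its lines, and join its pins straight in to them. An edge in the
margins is used by at most one lead, one connection to a pin, and one wire running
along its own line.
\end{proof}

When the wires are already nearly in the right positions, far fewer lines are
needed. The proof uses the interval colouring argument of Hashimoto and
Stevens~\cite{hashimoto}.

\begin{lemma}\label{lem:join}
Consider two wirings, with $p_1$ and $p_2$ columns and with $q$ rows each. Suppose
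that their loose ends use only $x$ evenly spaced pins on each horizontal side and
$y$ evenly spaced pins on each vertical side. Place them side by side, and suppose
that the loose ends on the common side match. Let $t$ and $p$ be integers with
\[
p-(p_1+p_2+2t)\in\{0,1\},\quad p\ge80x,\quad q\ge40y,\quad
t\ge\frac{4x|p_1-p_2|}{p}+3.
\]
Then the union extends to a wiring with $p$ columns and $q+2t$ rows, in which the
pins of each side are led, in order, to evenly spaced pins. There are $2x$ of these
on each horizontal side and $y$ on each vertical side.
\end{lemma}

\begin{proof}
Add a margin of $t$ lines on each side, and one more column if necessary. On the top
side, each pin must be moved horizontally by at most $\delta:=|p_1-p_2|/2+2t+2$.
Associate to each pin the interval between its old and new columns. The number of
these intervals that contain a given column is at most
\[
(2\delta+1)\frac{2x}{p}+1\le\frac t2+\frac{4t+5}{40}+1\le t.
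\]
So the intervals can be assigned to the $t$ rows of the top margin, with
intersecting intervals in different rows. Each wire goes up to its row, along it,
and then up to its new pin.

The bottom side is the same. On the vertical sides each pin moves by at most $2t+2$,
and the same count applies. The margins overlap in the corners, but no grid edge is
used more than three times.
\end{proof}

The last lemma of this section places several graphs in a row. Some of them may
receive very thin rectangles, and the quadratic terms pay for this.

\begin{lemma}\label{lem:row}
Let $0<\beta\le10^{-3}$ and $1\le m\le5$. Let $A_1,\ldots,A_m>0$ have sum $a$, let
$0\le u\le\sqrt a/100$, and let $\gamma,\gamma_1,\ldots,\gamma_m\in[0,2\beta]$.
Suppose that, for each $i$:
\begin{enumerate}
\item a graph $G_i$, possibly with loose ends, fits in $W\times H$ whenever $W,H>0$
and $WH\ge A_i+u(W+H)+\gamma_i(W^2+H^2)$; and
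\item either $\gamma_i\le\gamma$, or else $A_i\le0.55a$ and $0.6\gamma_i\le\gamma$.
\end{enumerate}
Then the wirings of the $G_i$ can be chosen to fit side by side in $W\times H$
whenever $W\ge H>0$ and
\[
WH\ge(1+40\beta)a+u(W+mH)+\gamma W^2.
\]
\end{lemma}

\begin{proof}
The last inequality holds for $W=H=2\sqrt a$, so we may assume that $H\le2\sqrt a$.
Let $A_i':=A_i+uH+8\beta a$, and note that $\gamma_iH^2\le8\beta a$. By hypothesis,
$\sum_jA_j'\le W(H-u-\gamma W)$. So the widths $W_i:=WA_i'/\sum_jA_j'$ add up to
$W$, and satisfy
\[
W_iH\ge A_i+u(W_i+H)+\gamma_iH^2+\gamma WW_i.
\]
It remains to check that $\gamma W\ge\gamma_iW_i$. This is clear if
$\gamma_i\le\gamma$. Otherwise $A_i'\le0.6a$, so $W_i\le0.6W$, and the inequality
follows from (2).
\end{proof}

\section{The area demanded by each node}\label{sec:demands}

Let $c$ be as in Lemma~\ref{lem:routes}, and let $\kappa:=1000c$. We choose three
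more absolute constants $K$, $K_1$ and $K_2$, each sufficiently large in terms of
the previous ones, and put
\[
D:=K_1\log n,\qquad\beta:=1/D,\qquad\Lambda:=K_2D\log D.
\]
In this section, the constants hidden in $O(\cdot)$ do not depend on $K$, $K_1$ or
$K_2$.

We define the \emph{demand} $A$ of each node of $\tree$, working upwards from the
leaves. Let $a$ denote the sum of the demands of the children of the node. If the
node is a square that is cut into $Q_1,\ldots,Q_4$, let $\mu_i:=A(Q_i)/a$, and define
its \emph{imbalance} as $s:=\max_i|4\mu_i-1|$. Note that $s\le3$. We put
\[
A:=\begin{cases}
\Lambda&\text{for a cluster with one vertex,}\\
(1+K\beta)a+KD(k(Y)+1)^2&\text{for any other cluster or chain $Y$,}\\
a+KD\,S(R)^2&\text{for a part $R$,}\\
(1+K\beta)a+K(s\ell+1)\sqrt a&\text{for a cut square of side $\ell$,}\\
a+D\ell^2&\text{for a cell of side $\ell$.}
\end{cases}
\]
Every square of side $\ell$ has $A\ge D\ell^2$, and every cut square has
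$a\ge D\ell^2$.

\subsection{The demands are small}

Call a cut square \emph{light} if $a\le D^2\ell^2$.

\begin{lemma}\label{lem:imbalance}
In a mesh of side $S$, the sum of $s^2\ell^2$ over the light squares is
$O(S^2\log D)$.
\end{lemma}

\begin{proof}
Let $\varphi(x):=\ln(x/(x+D))$. This function is increasing and concave, and
$-\ln(1+D)\le\varphi(x)<0$ for $x\ge1$. For a square $Q$ of side $\ell$, let
$x(Q):=A(Q)/(D\ell^2)\ge1$.

Suppose that $Q$ is cut into $Q_1,\ldots,Q_4$. The mean of the numbers $x(Q_i)$ is
$\bar x:=a/(D\ell^2)\le x(Q)$, and $x(Q_i)=4\mu_i\bar x$. By concavity,
\[
\Delta(Q):=\ell^2\varphi(x(Q))-\sum_{i=1}^4(\ell/2)^2\varphi(x(Q_i))\ge0.
\]
If $Q$ is light, then $\bar x\le D$. For $0<x\le4\bar x$ we then have
\[
-\varphi''(x)=\frac1{x^2}-\frac1{(x+D)^2}\ge\frac9{25x^2}\ge\frac1{45\bar x^2},
\]
and Taylor's formula at $\bar x$ gives $\Delta(Q)\ge s^2\ell^2/360$. The sum of
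$\Delta(Q)$ over all cut squares telescopes, and is at most $S^2\ln(1+D)$.
\end{proof}

\begin{lemma}\label{lem:demand}
Every set node $X$ satisfies $\Lambda|X|\le A(X)\le1.1\Lambda|X|$.
\end{lemma}

\begin{proof}
The lower bound holds because $A\ge a$ at every node.

For the upper bound, consider a cut square. We have $\sqrt a\le\beta a+D$. If the
square is light, then $s\ell\sqrt a\le\beta a+Ds^2\ell^2$. Otherwise
$s\ell\sqrt a\le3\beta a$. Hence every node other than a one-vertex cluster satisfies
$A\le(1+5K\beta)a+e$, where we take $e=KD(1+s^2\ell^2)$ for a light square, $e=KD$
for any other cut square, and $e$ equal to the last term in the definition of $A$ for
the remaining nodes.

A mesh of side $S$ has at most $S^2$ cut squares, and its cells have total area
$S^2$. By Lemmas~\ref{lem:workhorse} and~\ref{lem:imbalance}, the sum of the terms
$e$ over the subtree rooted at $X$ is $O(KD\log D\cdot|X|)$. If $h=O(\log n)$ is the
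height of $\tree$, it follows that
\[
A(X)\le(1+5K\beta)^h\bigl(\Lambda+O(KD\log D)\bigr)|X|.
\]
The choice of $K_1$ makes the first factor at most $1.02$, and the choice of $K_2$
makes the second at most $1.02\Lambda$.
\end{proof}

\subsection{The demands are sufficient}

Let $Q$ be a square of side $\ell$ in a mesh. The \emph{graph of} $Q$ consists of the
graphs $G[U]$, for the clusters $U$ of the cells in $Q$, together with the portions
of the routes that lie in $Q$. A portion that reaches the boundary of $Q$ has a loose
end at the corresponding slot. A \emph{block of size} $W\times H$ for $Q$ is a wiring
of this graph with exactly $\lfloor W\rfloor$ columns and $\lfloor H\rfloor$ rows, in
which the $c\ell$ slots on each side of $Q$ correspond, in order, to $c\ell$ evenly
spaced pins on that side.

For a set node $X$, let $\gamma(X)$ be $\beta$ if $X$ is a cluster, $1.1\beta$ if it
is a part, and $1.5\beta$ if it is a chain.

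\begin{lemma}\label{lem:wiring}
Let $W,H>0$.
\begin{enumerate}
\item If $X$ is a set node and $WH\ge A(X)+\gamma(X)(W^2+H^2)$, then $G[X]$ fits in
$W\times H$.
\item If $Q$ is a square of side $\ell$ and
\begin{equation}\label{eq:adm}
WH\ge A(Q)+\kappa\ell(W+H)+\beta(W^2+H^2),
\end{equation}
then $Q$ has a block of size $W\times H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction, working upwards in $\tree$. By symmetry we may assume that
$W\ge H$. Note that \eqref{eq:adm} implies $H>\kappa\ell$.

\medskip\noindent{\sc Case 1.} \emph{$X$ is a cluster with one vertex.}

We have $D\le\Lambda\le WH-\beta W^2\le DH^2/4$. So $H\ge2$, and a vertex fits.

\medskip\noindent{\sc Case 2.} \emph{$X$ is any other cluster, or a chain.}

Let $k:=k(X)$ and $\gamma:=\gamma(X)-0.1\beta$. Since
$8kW\le0.1\beta W^2+160Dk^2$, we have $H>8k$ and
\[
(W-4k)(H-4k)\ge WH-8kW\ge(1+40\beta)a+\gamma W^2.
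\]
We apply Lemma~\ref{lem:row} to the children of $X$, with $u=0$. By
Lemma~\ref{lem:demand}, a child with at most $|X|/2$ vertices has demand at most
$0.55a$. If $X$ is a cluster, then every child is of this kind, and
$\gamma=0.9\beta=0.6\cdot1.5\beta$. If $X$ is a chain, then $\gamma=1.4\beta$, the
median has coefficient $1.1\beta$, and the other children have at most $|X|/2$
vertices. So condition (2) of Lemma~\ref{lem:row} holds, and the children fit in
$(W-4k)\times(H-4k)$. We restore the $k$ edges between them by
Lemma~\ref{lem:insert}.

\medskip\noindent{\sc Case 3.} \emph{$X$ is a part.}

Let $S:=S(X)$. Since $\kappa S(W+H)\le0.1\beta(W^2+H^2)+5\kappa^2DS^2$, the home of
$X$ satisfies \eqref{eq:adm}. No route leaves the home, so its block is a wiring of
$G[X]$.

\medskip\noindent{\sc Case 4.} \emph{$Q$ is a cell.}

By \eqref{eq:adm}, $(W-16c\ell)(H-16c\ell)\ge a+\beta(W^2+H^2)$. So the cluster of
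$Q$, if there is one, fits in $(W-16c\ell)\times(H-16c\ell)$. Each portion of a route
in $Q$ uses a slot of $Q$, so there are at most $4c\ell$ portions. We add them by
Lemma~\ref{lem:insert}.

\medskip
From now on $Q$ is cut into four squares. We first observe that a block exists if
\begin{equation}\label{eq:hard}
WH-40c\ell(W+H)\ge(1+40\beta)a+\tfrac12\kappa\ell(W+4H)+\beta W^2.
\end{equation}
Indeed, apply Lemma~\ref{lem:row} with $m=4$, $\gamma=\gamma_i=\beta$ and
$u=\kappa\ell/2$. This is allowed because $\ell\le\sqrt{\beta a}$. It shows that
blocks for the four children fit side by side in $(W-40c\ell)\times(H-40c\ell)$.
Using eight more columns and two more rows, we turn their loose ends into temporary
vertices. At most $8c\ell$ wires are needed to join these to each other and to the
pins of $Q$, and Lemma~\ref{lem:insert} provides them.

\medskip\noindent{\sc Case 5.} \emph{$Q$ is cut and $W>10H$.}

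Here $\frac12\kappa\ell(W+4H)\le0.7\kappa\ell W$, and $40c\le0.3\kappa$. So
\eqref{eq:adm} implies \eqref{eq:hard}.

\medskip
In the two remaining cases $W\le10H$, so $W+H\le4\sqrt{WH}$ and $W^2+H^2\le11WH$. We
claim that
\begin{equation}\label{eq:slack}
WH-a-\kappa\ell(W+H)-\beta(W^2+H^2)\ge
\frac K8\Bigl((s\ell+1)\sqrt{WH}+\beta WH\Bigr).
\end{equation}
If $WH\le8a$, this follows from \eqref{eq:adm} and the definition of $A(Q)$. If
$WH>8a$, then $WH-a>\frac78WH$. Since $1\le\ell\le\sqrt{\beta WH}$, all the other
terms in \eqref{eq:slack} are $O(K\sqrt\beta\,WH)$. So the claim holds by the choice
of $K_1$.

\medskip\noindent{\sc Case 6.} \emph{$Q$ is cut, $W\le10H$, and $s>1/100$.}

To obtain \eqref{eq:hard}, it suffices that the left-hand side of \eqref{eq:slack}
exceed a quantity that is $O(\ell\sqrt{WH}+\beta WH)$. This holds by the choice of
$K$, since $\ell<100s\ell$.

\medskip\noindent{\sc Case 7.} \emph{$Q$ is cut, $W\le10H$, and $s\le1/100$.}

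Here we keep the four children in their natural positions. Let $Q_1,Q_2$ be the two
on the left, and $Q_3,Q_4$ the two on the right. Put
\[
t:=\lceil4cs\ell\rceil+4,\qquad W':=W-6t,\qquad H':=H-4t.
\]
Both $W'$ and $H'$ are positive, as $H>\kappa\ell$. For $i=1,2$, let
\[
W_i:=(\mu_1+\mu_2)W',\qquad H_i:=\frac{\mu_i}{\mu_1+\mu_2}H',
\]
and define $W_i,H_i$ for $i=3,4$ in the same way. Then $W_iH_i=\mu_iW'H'$. Also
$\mu_i\ge(1-s)/4$, $W_i\le(1+3s)W/2$ and $H_i\le(1+3s)H/2$. Dividing by $\mu_i$, we
see that $Q_i$ satisfies \eqref{eq:adm} for the size $W_i\times H_i$ provided that
\[
W'H'\ge a+(1+5s)\kappa\ell(W+H)+2\beta(W^2+H^2).
\]
This follows from \eqref{eq:slack} and the choice of $K$, because
$W'H'\ge WH-6t(W+H)$ and $t=O(s\ell+1)$.

So each $Q_i$ has a block of size $W_i\times H_i$, and each such block has at least
$499c\ell$ rows and columns. We use Lemma~\ref{lem:join}, with rows and columns
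interchanged, to stack the blocks of $Q_1$ and $Q_2$, and likewise those of $Q_3$ and
$Q_4$. This gives two wirings with $\lfloor H'\rfloor+2t$ rows, and with
$\lfloor W_1\rfloor+2t$ and $\lfloor W_3\rfloor+2t$ columns. We join these by
Lemma~\ref{lem:join} once more.

In all three applications $x=c\ell/2$, $y\le c\ell$ and $|p_1-p_2|\le2sp+1$. Thus
$4x|p_1-p_2|/p+3\le4cs\ell+4\le t$, as the lemma requires. The result has
$\lfloor W\rfloor$ columns, $\lfloor H\rfloor$ rows, and evenly spaced pins. It is
the required block.
\end{proof}

\section{Proof of Theorems~\ref{thm:planar} and~\ref{thm:general}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Let $A$ be the demand of the root $V(G)$. By Lemma~\ref{lem:demand},
$A\le1.1\Lambda n=O(n\log n\log\log n)$. By Lemma~\ref{lem:wiring}, $G$ fits in
$2\sqrt A\times2\sqrt A$.

To turn the wiring into a layout, replace each grid point by a square subgrid of
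constant side, and each grid edge by four parallel lanes, one for each wire that uses
it. Inside each subgrid, at most $16$ lanes have to be joined in pairs, or at most
$4$ lanes have to be joined to one vertex. There are finitely many such tasks, and
each can be carried out with proper crossings in a large enough subgrid. So the area
grows by only a constant factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The lower bound was noted in the introduction. For the upper bound, take a
crossing-minimal drawing of $G$. In it, adjacent edges do not cross and no two edges
cross twice. Turning each crossing into a vertex therefore gives a simple planar
graph $P$ of maximum degree at most $4$, with $N=n+\ucr(G)=O(n^2)$ vertices.

By Theorem~\ref{thm:planar}, $P$ has a layout of area $O(N\log n\log\log n)$. Each
edge of $G$ corresponds to a path of $P$, and these paths are edge-disjoint. Drawing
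each edge along its path gives a wiring of $G$ in the same grid. We turn it into a
layout as in the previous proof.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The lower bound in Theorem~\ref{thm:general} is attained by square grids. The tree of
meshes shows that the factor $\log n$ in the upper bound cannot be replaced by
anything of smaller order, so only the factor $\log\log n$ is in question.

That factor enters in one place, as the term $\log D$ in Lemma~\ref{lem:imbalance}.
It is the logarithm of the range of densities $a/\ell^2$ over which imbalances have
to be paid for. Lemma~\ref{lem:workhorse}, which contains everything we use about
planarity, has no such loss. What is left of the problem is therefore a question
about a single square mesh with rectangles of prescribed areas attached to its cells.

In Case~7 we pay for an imbalance $s$ with a margin of width proportional to $s\ell$.
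One could instead try to deform the mesh gradually, so that imbalances at different
scales partly cancel. We expect that this would give area $O(n\log n)$ for all planar
graphs of maximum degree $4$, but we have not proved it.

\end{document}
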